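\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Af}{\mathbb A_f}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\fl}{\mathfrak l}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Mp}{\mathrm{Mp}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}

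\begin{document}

\title[Gross--Kohnen--Zagier for Darmon points]{The Gross--Kohnen--Zagier theorem\\ for archimedean Darmon points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Archimedean Darmon points are obtained by integrating a Hilbert modular form over chains bounded by non-algebraic cycles. Their traces are shown to be rational multiples of a single point, and the multiples are the Fourier coefficients of a Hilbert cusp form of weight $3/2$, as conjectured by G\"artner. The result holds for every modular elliptic curve over a totally real field, whether or not it is parametrised by a Shimura curve. Neither the algebraicity of the points nor Oda's period conjecture is assumed.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $F$ be a totally real field of degree $d\geq 2$, with real places $v_0,\dots,v_{d-1}$, and let $E$ be a modular elliptic curve over $F$. Fix an integer $1\leq r\leq d-1$ and a quaternion algebra $B$ over $F$ whose split real places are $v_0,\dots,v_r$, and to which the automorphic representation $\pi$ of $E$ transfers. The choice $B=\mathrm M_2(F)$ is always available. The Shimura variety $X$ of $B$ has complex dimension $r+1$. A quadratic extension $K\subset B$ that is complex at $v_0$ and real at $v_1,\dots,v_r$ gives rise to compact cycles of \emph{real} dimension $r$ on $X$.

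Darmon \cite[Ch.~8]{Da}, Darmon--Logan \cite{DL} and G\"artner \cite{Ga} integrate the modular form of $E$ over chains bounded by these cycles. They conjecture that the resulting \emph{Darmon points}, called ATR points when $r=d-1$, are points of $E$ over ring class fields of $K$. The construction is of most interest when no Shimura curve over $F$ parametrises $E$, for instance when $d=2$ and $E$ has good reduction everywhere.

\medskip
The theorem of Gross, Kohnen and Zagier \cite{GKZ} asserts that the traces of Heegner points of varying discriminant lie on a line, and that their positions on it are the coefficients of a modular form of weight $3/2$. It was reproved by Borcherds \cite{Bo}, and extended to totally real fields by Yuan--Zhang--Zhang \cite{YZZ} and Bruinier \cite{Bru}. These results belong to the case $r=0$, where the cycles are algebraic. Analogues for $p$-adic Stark--Heegner points over $\Q$ are due to Darmon--Tornar\'ia \cite{DT} and Darmon--Vonk \cite{DV}.

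Following a conjecture in \cite{DT}, G\"artner \cite{Ga} predicted the same behaviour for archimedean Darmon points. He related their cycles to the special cycles of Kudla, with the aim of adapting \cite{YZZ}. No case with $r\geq1$ appears to have been established. The theoretical work on these points has concerned their period lattices \cite{GM} and the special case of $\Q$-curves \cite{DRZ}.

\medskip
This article proves G\"artner's conjecture, with the generating series normalised as in \cite{GKZ}. To each totally positive $m\in F$ is attached a field $K_m$ as above and a point $P(m)\in E(F_{v_0})$, which is a weighted sum of traces of Darmon points of $K_m$. The main result, Theorem \ref{thm:gkz}, produces a point $P_0\in E(F_{v_0})$, an integer $N\geq1$ and a Hilbert cusp form $\sum c(m)q^m$ of weight $3/2$ with integer coefficients, in Shimura correspondence with $E$, such that
\[
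N\cdot P(m)=c(m)\cdot P_0\qquad\text{for all } m.
\]
The point $P_0$ is independent of the level and of the weights. Hence all traces attached to $E$, $B$ and $v_0$ generate a group of rank at most one. They are all algebraic as soon as one of infinite order is, and the trace attached to $K$ is torsion whenever $L(E^K,1)=0$, where $E^K$ is the quadratic twist. The algebraicity of $P_0$, and the expected relation between $P_0$ and $L'(E,1)$, are not proved here.

\bigskip
Chapter \ref{sec:points} describes the cycles in terms of a ternary quadratic space $V$, and defines their Abel--Jacobi invariants in $\R/\Z$. Chapter \ref{sec:theta} recalls the theta series of Kudla and Millson \cite{KM1,KM2} and proves a rationality lemma for modular forms.

\bigskip
Chapter \ref{sec:modularity} shows that the Abel--Jacobi invariants form a modular generating series. As in \cite{Bo} and \cite{YZZ}, a positive definite space is added to $V$, and its theta series is divided out at the end. In \cite{YZZ} the vanishing of $H^1$ of the larger variety reduces modularity in the Picard group to modularity in cohomology. Darmon, Gehrmann and Lipnowski \cite[\S\S3.1, 3.3]{DGL} use a vanishing theorem in a similar way for cycles that are divisors at a $p$-adic place and totally geodesic at the real place, and that technique is applied here with $v_0$ in the role of $p$.

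No Picard group is available in the present setting, and it is replaced by the following construction. The cycle Poincar\'e dual to the given cusp form bounds a chain in the locally symmetric space $X'$ of the larger quadratic space. The integral of the Kudla--Millson theta series over this chain, corrected by an integral over $X$, is a holomorphic modular form. Modulo $\Z$, it is a multiple of the product of the generating series with a definite theta series.

\bigskip
Chapter \ref{sec:gkz} deduces the main result from Waldspurger's multiplicity one theorem, and spells it out for curves with everywhere good reduction over real quadratic fields.

\section{Darmon points}\label{sec:points}

This chapter defines the cycles and the points attached to them. Write $\Af$ for the finite adeles of $F$. For $m\in F$ put $m_i=v_i(m)$, and write $m\gg0$ if $m$ is totally positive.

\subsection{Special cycles}

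\subsubsection{Definitions}
Let $(V,Q)$ be a quadratic space over $F$, with $(x,x)=2Q(x)$. Assume that its negative index is $2$ at $v_0$, is $1$ at $v_1,\dots,v_r$, and is $0$ at the other real places. Let $D_i$ be the manifold of \emph{oriented} maximal negative subspaces of $V\otimes F_{v_i}$, and put $D=D(V)=D_0\times\dots\times D_r$. The factor $D_0$ has an invariant complex structure, and $D$ carries a tautological oriented vector bundle of rank $r+2$.

For $x\in V$ and $z\in D$, let $x_{z_i}$ be the orthogonal projection of $x$ to $z_i$, and set
\[
R_i(x,z)=-(x_{z_i},x_{z_i}),\qquad R=R_0+\dots+R_r.
\]
The positive definite majorant attached to $z$ is
\begin{equation}\label{eq:majorant}
\|x\|_z^2=2\Tr_{F/\Q}Q(x)+2R(x,z).
\end{equation}
The projections form a section of the tautological bundle, whose zero locus is denoted $D_x$. For $x\neq0$ this locus is empty unless $Q(x)\gg0$. In that case it is a co-oriented submanifold of codimension $r+2$.

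For a neat compact open subgroup $U\subset\SO(V)(\Af)$, put
\[
X_U=\SO(V)(F)\backslash \bigl(D\times\SO(V)(\Af)/U\bigr).
\]
Let $S(V)$ be the space of Schwartz functions on $V\otimes\Af$, and $S(V,\Z)$ the subgroup of integer-valued ones. For $\varphi\in S(V,\Z)^U$ and $m\gg0$, the \emph{special cycle} $Z(m,\varphi)$ is the locally finite cycle on $X_U$ whose pullback to $D\times\{g\}$ is
\[
\sum_{Q(x)=m}\varphi(g^{-1}x)\,D_x.
\]

\subsubsection{The ternary space}
Fix $\delta\in F^\times$ that is negative at $v_1,\dots,v_r$ and positive at the other real places. Except in Chapter \ref{sec:theta}, the letter $V$ now denotes
\[
V=\{x\in B : \mathrm{Trd}(x)=0\},\qquad Q=\delta\cdot\Nrd.
\]
Its signature is $(1,2)$ at $v_0$, is $(2,1)$ at $v_1,\dots,v_r$, and is $(3,0)$ elsewhere. The group $\SO(V)$ is $G=B^\times/F^\times$ and each $D_i$ is a copy of $\C-\R$. Thus $X_U$ is the Shimura variety of $G$. It is oriented by its complex structure, and so the special cycles are oriented.

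Let $c_i$ be complex conjugation in the $i$-th variable. It reverses the orientations of both $D$ and the tautological bundle, and hence preserves the oriented cycles $D_x$.

A vector $x$ with $Q(x)=m\gg0$ generates in $B$ the field
\[
K_m=F(\sqrt{-\delta m}),
\]
whose real places are those above $v_1,\dots,v_r$. Its stabiliser is the anisotropic torus $T_x=K_m^\times/F^\times$. The cycle $D_x$ is the product of a pair of conjugate points in $D_0$ with a pair of conjugate geodesics in each of $D_1,\dots,D_r$. By Witt's theorem,
\begin{equation}\label{eq:orbits}
Z(m,\varphi)=\sum_{g\in T_x(\Af)\backslash G(\Af)/U}\varphi(g^{-1}x)\,Z(x,g),
\end{equation}
where $Z(x,g)$ is the image of the compact $r$-manifold $T_x(F)\backslash(D_x\times T_x(\Af)gU/U)$. The sum is finite. The orbit $G(\Af)x$ is closed, so each single $Z(x,g)$ equals $Z(m,\varphi)$ for a suitable $\varphi$.

One has $Z(x,g)=Z^+(x,g)+c_0Z^+(x,g)$, where $Z^+(x,g)$ is the part with $z_0$ in the upper half-plane. The components of $Z^+(x,g)$ are the cycles of \cite{DL} and \cite{Ga}. They are indexed by a narrow ring class group of $K_m$.

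\subsection{Abel--Jacobi invariants}

\subsubsection{Cuspidal cohomology}
Let $\cH^U$ be the space of real $(r+1)$-forms on $X_U$ in the complex span of the holomorphic cusp forms of top degree and their pullbacks by products of the $c_i$. Let $\cH$ be the union of the $\cH^U$, and write $*_0$ for the Hodge star in the variable $z_0$. The following facts are standard; see \cite{MS} when $X_U$ is compact and \cite{Ha} when it is not.
\begin{enumerate}[(H1)]
\item Every $\eta\in\cH^U$ is closed, has degree one in each variable, and decreases rapidly at the cusps. The form $*_0\eta$ also lies in $\cH^U$.
\item The space $\cH^U$ embeds into both $H^{r+1}_c(X_U,\R)$ and $H^{r+1}(X_U,\R)$. The two images are defined over $\Q$ and induce the same rational structure $\cH^U_\Q$.
\item Let $\fl$ be a prime of sufficiently large norm. Then no eigenvalue of the Hecke operator $T_\fl$ on $\cH^U$ is an eigenvalue on $H_r(X_U,\C)$, or is equal to $\mathrm N\fl+1$.
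\end{enumerate}
Call $h\in\Z[T_\fl]$ \emph{admissible} if it has degree zero, annihilates $H_r(X_U,\Z)$, and is invertible on $\cH^U$. Such operators exist by (H3).

Call $\varphi\in S(V,\Z)^U$ \emph{null} if $\varphi(0)=0$ and every $Z(m,\varphi)$ is a boundary. Since $Z(m,h\varphi)=hZ(m,\varphi)$, the function $h\varphi$ is null for every $\varphi\in S(V,\Z)^U$ and every admissible $h$.

\begin{definition}
Let $\varphi$ be null and let $\eta\in\cH^U$ have integral periods. The \emph{Abel--Jacobi invariant} of $Z(m,\varphi)$ is
\[
\alpha(m,\varphi,\eta)=\int_C\eta\ \in\R/\Z,\qquad\text{where }\partial C=Z(m,\varphi).
\]
\end{definition}

Fix a Haar measure on $G(\Af)$ with rational volumes. For any $\Q$-valued $\varphi\in S(V)^U$ and any $\eta\in\cH_\Q^U$, put
\[
\alpha_\Q(m,\varphi,\eta)=\vol(U)\cdot\alpha(m,h\varphi,h^{-1}\eta)\ \in\R/\Q,
\]
where $\alpha$ is extended by bilinearity. Hecke operators commute and are self-adjoint, so $\alpha_\Q$ does not depend on the admissible operator $h$. It equals $\vol(U)\alpha$ modulo $\Q$ whenever $\alpha$ is defined. Shrinking $U$ replaces cycles and chains by their full preimages, so $\alpha_\Q$ does not depend on $U$. By transport of structure,
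\begin{equation}\label{eq:invariance}
\alpha_\Q(m,g\varphi,g\eta)=\alpha_\Q(m,\varphi,\eta)\qquad\text{for all }g\in G(\Af).
\end{equation}

\subsubsection{Points on $E$}
Let $\pi^B$ be the transfer of $\pi$ to $G$. Let $\cH_E\subset\cH$ be the part of the $\pi^B$-isotypic subspace on which all $c_i$ act trivially. It is defined over $\Q$, and $\cH_E\otimes\C\cong\pi^B_f$.

For $\eta\in\cH_E$ with integral periods, the form $\omega=\eta+\sqrt{-1}\,{*_0}\eta$ is holomorphic in $z_0$. It is the form with trivial signs at $v_1,\dots,v_r$ used in \cite{DL,Ga}. Darmon points are the integrals of $\omega$, modulo periods, over chains bounded by the components of $Z^+(x,g)$. A fixed operator $h$ is applied first to make these null-homologous.

Oda's conjecture identifies the resulting complex torus with $E$ over $v_0$, up to isogeny. The conjectural reciprocity law says that the components of $Z^+(x,g)$ give a full set of conjugates over $K_m$. If $\partial C^+=hZ^+(x,g)$, the trace to $F$ is therefore represented by
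\[
\int_{C^+}\omega+\overline{\int_{C^+}\omega}=\int_{C^++c_0C^+}\eta ,
\]
which is the Abel--Jacobi invariant of $hZ(x,g)$. This number is real, so the trace can be defined without appeal to either conjecture. Fix an isomorphism of Lie groups $u\colon\R/\Z\to E(F_{v_0})^0$, given by the Weierstrass uniformisation.

\begin{definition}\label{def:points}
Fix $U$ and an admissible $h$. For $\varphi\in S(V,\Z)^U$ and $\eta\in\cH_E^U$ with integral periods, the \emph{trace of Darmon points} of index $m$ is
\[
P(m,\varphi,\eta)=u\bigl(\alpha(m,h\varphi,\eta)\bigr)\ \in E(F_{v_0}).
\]
\end{definition}

A real isogeny as in Oda's conjecture restricts to a multiple of $u$ on the real circle. Hence, when such an isogeny exists, Definition \ref{def:points} agrees with the usual one up to a rational factor independent of $m$.

\section{Theta series}\label{sec:theta}

In this chapter $V$ is an arbitrary quadratic space over $F$. Fix the additive character $\psi$ of the adeles modulo $F$ that equals $e^{2\pi\sqrt{-1}x}$ at each real place. The metaplectic group $\Mp_2(\Af)$ acts on $S(V)$ through the Weil representation, which commutes with $\SO(V)(\Af)$. The action factors through $\SL_2(\Af)$ if $\dim V$ is even.

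\subsection{Hilbert modular forms}

\subsubsection{Arithmetic properties}
For $k\in\frac12\Z$, let $M_k$ be the space of holomorphic Hilbert modular forms of parallel weight $k$ on all congruence subgroups. The group $\Mp_2(\Af)$ acts on these spaces, compatibly with products. Write $\tau=(\tau_i)$ for the variable, $y_i=\mathrm{Im}\,\tau_i$, and $q^m=\exp(2\pi\sqrt{-1}\sum m_i\tau_i)$. Since $d\geq2$, holomorphy at the cusps is automatic.

For a map $\lambda\colon\C\to\C$, let $f^\lambda$ be the series obtained by applying $\lambda$ to the coefficients of $f$. The following results of Shimura \cite{Sh1}, \cite[\S1]{Sh2} are needed for \emph{integral} $k$ only; see also \cite[\S6]{Ra}.
\begin{enumerate}[(M1)]
\item The space $M_k$ is spanned by forms with rational coefficients, and each such form has bounded denominators.
\item Let $\iota\in\mathrm{Aut}(\C)$ act on roots of unity by $s\in\widehat\Z^\times$. Then $(gf)^\iota=g_sf^\iota$ for $f\in M_k$ and $g\in\SL_2(\Af)$, where $g_s=\mathrm{diag}(s,1)\,g\,\mathrm{diag}(s,1)^{-1}$.
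\end{enumerate}
By (M1), the coefficients of any $f\in M_k$ span a finite-dimensional $\Q$-vector space, and $f^\lambda\in M_k$ for every $\Q$-linear $\lambda$.

\subsubsection{Rationality of equivariant maps}
The next lemma is an adelic version of a theorem of McGraw \cite{McG}.

\begin{lemma}\label{lem:rational}
Suppose $\dim V=2k$ is even, and let $\cF\colon S(V)^U\to M_k$ be linear and $\SL_2(\Af)$-equivariant. Let $\lambda\colon\C\to\Q$ be $\Q$-linear. Let $\cF^\lambda$ be the $\C$-linear map sending each $\Q$-valued $\varphi$ to $\cF(\varphi)^\lambda$. Then $\cF^\lambda$ is equivariant.
\end{lemma}

\begin{proof}
With $\iota$ and $s$ as in (M2), one has $(g\varphi)^\iota=g_s\varphi^\iota$. For upper unipotent $g$ this holds because $g$ acts through multiplication by $\psi(bQ(x))$. A lower unipotent element acts by the conjugate of such an operator under the Fourier transform. Since $\iota$ turns the Fourier transform for $\psi$ into a constant multiple of the one for $\psi(s\,\cdot)$, the formula holds for these elements too. The unipotent elements generate a dense subgroup, so it holds in general. By (M2), the map $\cF^\iota(\varphi)=\cF(\varphi^{\iota^{-1}})^\iota$ is therefore equivariant.

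Now fix $g$ and a $\Q$-valued $\varphi$. Write $g\varphi$ as a linear combination of $\Q$-valued functions $\varphi_1,\dots,\varphi_n\in S(V)^U$. The coefficients of $\cF(\varphi)$ and of the $\cF(\varphi_j)$ span a finite-dimensional $\Q$-subspace $L\subset\C$. The fixed field of $\mathrm{Aut}(\C)$ is $\Q$, so the restrictions of automorphisms span $\Hom_\Q(L,\C)$. Hence $\cF^\lambda$ agrees on $\varphi,\varphi_1,\dots,\varphi_n$ with one linear combination of the maps $\cF^\iota$. It follows that $\cF^\lambda(g\varphi)=g\cF^\lambda(\varphi)$.
\end{proof}

\subsection{Kudla--Millson forms}

\subsubsection{Local properties}
Suppose that $V$ has negative indices as in Chapter \ref{sec:points}. For $0\le i\le r$, let $\kappa_i(x)$ be the Kudla--Millson form on $D_i$, multiplied by $e^{2\pi Q(x)}$. It is a real form, of degree $2$ for $i=0$ and of degree $1$ otherwise. For $i\geq1$ it is $\sqrt2\,e^{-2\pi s^2}ds$, where $s$ is the coordinate of $x_{z_i}$ in the oriented line $z_i$. The following properties are due to Kudla and Millson \cite{KM1,KM2}. For the formulation of (K1) see \cite{Bra}, and for that of (K3) see \cite{BF}.
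\begin{enumerate}[(K1)]
\item The form $\kappa_i(x)$ is the pullback, by the section $z_i\mapsto x_{z_i}$, of the Gaussian Thom form of the tautological bundle.
\item The function $e^{-2\pi Q(x)}\kappa_i(x)$ is a Schwartz function of $x$, of weight $\frac12\dim V$ in the Weil representation.
\item For $y>0$ one has $y\frac{\partial}{\partial y}\kappa_i(\sqrt y\,x)=d\nu_i(\sqrt y\,x)$. Up to constant factors,
\[
\nu_0(x)=d^c\,e^{-2\pi R_0},\qquad \nu_i(x)=s\,e^{-2\pi R_i}\quad(i\geq1).
\]
\end{enumerate}
For $y\in\R_{>0}^d$ put $\kappa(x,y)=\kappa_0(\sqrt{y_0}\,x)\wedge\dots\wedge\kappa_r(\sqrt{y_r}\,x)$. Write $\kappa(x,t)$ for its value at $y=(t,\dots,t)$.

By (K1), the form $\kappa(x,y)$ is closed and equivariant. If a totally positive definite space $W$ is added to $V$, then $\kappa(x+w,y)$ restricts to $\kappa(x,y)$ on $D(V)$ for all $w\in W$. Moreover
\begin{equation}\label{eq:gauss}
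|\kappa(x,t)|_z\ll(1+t\|x\|_z^2)^{(r+2)/2}\,e^{-2\pi tR(x,z)},
\end{equation}
and the derivatives satisfy the same bound with larger exponents. Finally, $\kappa(x,t)$ has the \emph{Thom property} for $x\neq0$. As $t\to\infty$ it converges to the current of integration over $D_x$, and its integral over a compact chain of dimension $r+2$ transverse to $D_x$ converges to the intersection number.

\subsubsection{The theta series}
For $\varphi\in S(V)^U$, define closed $(r+2)$-forms on $X_U$ by
\[
\Theta_m(y,\varphi)=\sum_{Q(x)=m}\varphi(g^{-1}x)\,\kappa(x,y),\qquad
\Theta(\tau,\varphi)=\sum_{m\in F}\Theta_m(y,\varphi)\,q^m .
\]
These forms and their derivatives have moderate growth on $X_U$, locally uniformly in $\tau$. By (K2) and Poisson summation, $\Theta(\tau,\varphi)$ transforms in $\tau$ like a Hilbert modular form of weight $\frac12\dim V$, and depends $\Mp_2(\Af)$-equivariantly on $\varphi$. By (K3),
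\begin{equation}\label{eq:dbar}
\frac{\partial\Theta}{\partial\bar\tau_i}=\pm\frac{\sqrt{-1}}{2y_i}\,d\Psi_i\qquad(0\leq i\leq r),
\end{equation}
where $\Psi_i$ is obtained from $\Theta$ by replacing $\kappa_i$ with $\nu_i$. The series $\Theta$ is holomorphic in the other $\tau_i$.

For a totally positive definite space $W$ and $\varphi_W\in S(W)$, put
\[
\theta(\varphi_W)=\sum_{w\in W}\varphi_W(w)\,q^{Q(w)}\in M_{(\dim W)/2}.
\]
This series also depends equivariantly on $\varphi_W$.

\section{Modularity of Abel--Jacobi invariants}\label{sec:modularity}

In this chapter $V$ is again the ternary space, and $\eta$ is not required to be an eigenform.

\subsection{Modularity theorems}
For a $\Q$-linear map $\lambda\colon\R/\Q\to\Q$, a form $\eta\in\cH_\Q$ and a $\Q$-valued $\varphi\in S(V)$, consider the formal series
\[
A_\lambda(\varphi,\eta)=\sum_{m\gg0}\lambda\bigl(\alpha_\Q(m,\varphi,\eta)\bigr)\,q^m .
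\]
Extend $A_\lambda$ to a $\C$-bilinear map.

\begin{theorem}\label{thm:modQ}
The series $A_\lambda(\varphi,\eta)$ is a Hilbert cusp form of weight $3/2$. The map $\varphi\mapsto A_\lambda(\varphi,\eta)$ is $\Mp_2(\Af)$-equivariant.
\end{theorem}

\begin{theorem}\label{thm:modZ}
Let $\varphi\in S(V,\Z)^U$ be null and let $\eta\in\cH^U$ have integral periods. Then the $\alpha(m,\varphi,\eta)$ span a finite-dimensional subspace of $\R/\Q$.

Let $\xi_1,\dots,\xi_n$ be real numbers whose images in $\R/\Q$ are linearly independent and span a space containing it. Then there are an integer $N\geq1$ and cusp forms $\sum c_j(m)q^m$ of weight $3/2$ with integer coefficients such that
\[
N\cdot\alpha(m,\varphi,\eta)\equiv\sum_{j=1}^nc_j(m)\,\xi_j\pmod\Z\qquad\text{for all }m\gg0.
\]
\end{theorem}

Both theorems are proved in Section \ref{sec:division}. Let $W=F^3$ with the sum of squares, and put $V'=V\oplus W$. This space has signature $(4,2)$ at $v_0$ and $(5,1)$ at $v_1,\dots,v_r$. The essential step is the following statement.

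\begin{proposition}\label{prop:key}
Let $U\subset G(\Af)$ and $U'\subset\SO(V')(\Af)$ be neat compact open subgroups, and let $\eta\in\cH^U$ have integral periods. There are a non-zero integer $N$ and an $\SL_2(\Af)$-equivariant linear map
\[
\cF\colon S(V')^{U'}\longrightarrow M_3
\]
with the following property. Suppose that $\varphi\in S(V,\Z)^U$ is null, that $\varphi_W\in S(W,\Z)$, and that $\varphi\otimes\varphi_W$ is $U'$-invariant. Then $\cF(\varphi\otimes\varphi_W)$ has real coefficients, and
\begin{equation}\label{eq:key}
\cF(\varphi\otimes\varphi_W)\equiv N\cdot\theta(\varphi_W)\cdot\sum_{m\gg0}\alpha(m,\varphi,\eta)\,q^m\pmod\Z .
\end{equation}
\end{proposition}

Replacing $U$ by $U\cap U'$ multiplies $\alpha$ by the index. It may therefore be assumed in the proof that $U\subset U'$. Put $X=X_U$, let $X'$ be the space of level $U'$ attached to $V'$, and let $j\colon X\to X'$ be the natural map.

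\subsection{A bounding chain}

\subsubsection{Cohomology of $X'$}

\begin{lemma}\label{lem:vanishing}
On each component of $X'$, every class in $H^{r+1}(X',\R)$ is represented by a form invariant under the identity component of $\SO(V')(F\otimes\R)$.
\end{lemma}

\begin{proof}
A component of $X'$ is the quotient of a component of $D(V')$ by a torsion-free irreducible arithmetic lattice $\Gamma'$.

We first check that every class has a square-integrable harmonic representative. If $X'$ is compact, this is Hodge theory. Otherwise $V'$ is isotropic, so $r+1=d$, and $V'$ has Witt index one because of its signature at $v_1$. A minimal rational parabolic subgroup of $\mathrm{Res}_{F/\Q}\SO(V')$ then has an abelian unipotent radical $\mathfrak u$ of dimension $4d$, on which the split torus acts through a single root $\beta$.

By \cite[Theorem 7.4]{Bor1}, every class of degree $k$ has a closed square-integrable representative, provided that $\rho-\nu$ is positive for all weights $\nu$ of $\bigoplus_{i\le k}\wedge^i\mathfrak u$. Here $\rho=2d\beta$ is the half-sum of the roots, so the condition reads $k<2d$. It holds for $k=r+1$. A closed square-integrable form on a complete manifold is cohomologous to a square-integrable harmonic form \cite[\S2]{Bor1}.

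By \cite{BG}, the square-integrable harmonic forms come from the relative Lie algebra cohomology of the representations $\Pi=\Pi_0\otimes\dots\otimes\Pi_r$ in the discrete spectrum of $\Gamma'$. If one factor $\Pi_i$ is trivial then so is $\Pi$, because $\Gamma'$ is irreducible. This case gives the invariant forms.

Suppose that no factor is trivial. Then no $\Pi_i$ has cohomology in degree $0$. The factor $\Pi_0$ has none in degree $1$ either, because $\SO(4,2)$ is simple of real rank two \cite[Ch.~V, \S3]{BW}. By the K\"unneth formula, $\Pi$ has no cohomology in degrees below $r+2$.
\end{proof}

\subsubsection{The dual cycle}

\begin{lemma}\label{lem:chain}
There are an integer $N\geq1$, a compact integral $(r+1)$-cycle $Y$ in $X$, a compact integral $(r+2)$-chain $C$ in $X'$, and a real current $\gamma$ of degree $r$ on $X$, with the following properties.
\begin{enumerate}[(a)]
\item The cycle $Y$ misses the images of all the $D_x$ with $x\in V$, $x\neq0$.
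\item The current $\gamma$ is smooth outside $Y$ and decreases rapidly at the cusps.
\item For every $(r+1)$-form $\beta$ on $X$ such that $\beta$ and $d\beta$ have moderate growth,
\[
\int_Xd\beta\wedge\gamma=N\int_X\beta\wedge\eta-\int_Y\beta.
\]
\item $\partial C=j_*Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Rapidly decreasing forms compute cohomology with compact supports \cite[Theorem 5.2]{Bor2}. By (H2) one can therefore write $N\eta=\eta_c+d\mu$. Here $\mu$ is rapidly decreasing, and $\eta_c$ has compact support and is Poincar\'e dual to an integral cycle $Y$. The images of the $D_x$ form a countable family of manifolds of dimension $r$. Since $r+(r+1)<\dim X$, a general choice of $Y$ satisfies (a).

Let $\delta_Y$ be the current of integration over $Y$. Then $\eta_c-\delta_Y=d\gamma_c$ for a compactly supported current $\gamma_c$. It can be chosen smooth outside $Y$. Indeed, if $P$ is a properly supported parametrix of the Hodge Laplacian, then $d^*P\,d\gamma_c$ is a primitive up to a smooth form, and $P$ is pseudolocal. The current $\gamma=\pm(\gamma_c+\mu)$ satisfies (b) and (c).

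Let $\beta'$ be an invariant $(r+1)$-form on a component of $X'$. On each component of $X$, the form $j^*\beta'$ is a polynomial in the area forms of the $D_i$. It is thus closed and bounded, and has even degree in $z_0$ and in every other variable. By (H1) the form $j^*\beta'\wedge\eta$ has odd degree in $z_0$, and so it vanishes, being of top degree. Now (c) gives $\int_Yj^*\beta'=0$.

By Lemma \ref{lem:vanishing}, the class of $j_*Y$ in $H_{r+1}(X',\Z)$ is torsion. After multiplying $N$, $Y$ and $\gamma$ by its order, one obtains $C$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:key}}

\subsubsection{Holomorphy}
For an $(r+2)$-form $\Omega$ on $X'$ of moderate growth along $X$, put
\[
\Lambda(\Omega)=\int_C\Omega+\int_Xj^*\Omega\wedge\gamma .
\]
By Stokes' formula and Lemma \ref{lem:chain}, the integrals over $Y$ cancel when $\Omega$ is exact:
\begin{equation}\label{eq:exact}
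\Lambda(d\beta)=N\int_Xj^*\beta\wedge\eta .
\end{equation}
Let $\Theta'$, $\Theta'_m$ and $\Psi'_i$ denote the series of Chapter \ref{sec:theta} for $V'$. Define
\[
\cF(\varphi')(\tau)=\Lambda\bigl(\Theta'(\tau,\varphi')\bigr),\qquad\varphi'\in S(V')^{U'}.
\]
This function transforms with weight $3$ and is equivariant in $\varphi'$.

\begin{lemma}\label{lem:holo}
The function $\cF(\varphi')$ is holomorphic.
\end{lemma}

\begin{proof}
By \eqref{eq:dbar} and \eqref{eq:exact}, it suffices to show that $\int_Xj^*\Psi'_i\wedge\eta=0$ for $0\leq i\leq r$.

For $i\geq1$ the form $j^*\Psi'_i$ has degree $2$ in $z_0$, while $\eta$ has degree $1$ in $z_0$. Their product is therefore zero.

For $i=0$, let $\Xi$ be the $r$-form on $X$ obtained from $j^*\Theta'$ by replacing $\kappa_0$ with the function $e^{-2\pi y_0R_0}$. It has moderate growth, as do its derivatives, and it is closed in the variables $z_1,\dots,z_r$. On the curve $D_0$ the operator $d^c$ on functions is a constant multiple of $*_0d$. By (K3), the form $j^*\Psi'_0$ is thus a constant multiple of $*_0d\Xi$. Finally
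\[
\int_X*_0d\Xi\wedge\eta=-\int_Xd\Xi\wedge*_0\eta=0,
\]
because $*_0\eta$ is closed and rapidly decreasing by (H1).
\end{proof}

\subsubsection{Fourier coefficients}
Now let $\varphi'=\varphi\otimes\varphi_W$ be as in the proposition, and fix $m\in F$. The $m$-th Fourier coefficient of $\cF(\varphi')$ is the real number
\[
a(m)=\Lambda\bigl(\Theta'_m(y,\varphi')\bigr).
\]
By Lemma \ref{lem:holo} it does not depend on $y$. It will be computed by taking $y=(t,\dots,t)$ and letting $t\to\infty$.

\begin{lemma}\label{lem:limC}
The integral $\int_C\Theta'_m(t,\varphi')$ tends to an integer.
\end{lemma}

\begin{proof}
For $x\in V$ and $w\in W$ one has $D_{x+w}\cap D(V)=D_x$. Since $\varphi(0)=0$, only vectors with $x\neq0$ contribute along $j(X)$. By Lemma \ref{lem:chain}(a), none of the submanifolds $D_{x+w}$ that contribute to $\Theta'_m$ meets $\partial C$. As $\Theta'_m$ is closed, one may move $C$, keeping its boundary fixed, so that it is transverse to all of them.

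Lift each simplex of $C$ to $D(V')$. By \eqref{eq:majorant}, only finitely many contributing vectors have $R\leq1$ somewhere on a given simplex, and none of these vectors is zero. By \eqref{eq:gauss}, the total contribution of the others tends to $0$. The Thom property now gives the claim.
\end{proof}

Let $\mathcal W$ be the finite set of $w\in W$ with $\varphi_W(w)\neq0$ and $m-Q(w)\gg0$. Consider the compact $r$-cycle
\[
Z=\sum_{w\in\mathcal W}\varphi_W(w)\,Z(m-Q(w),\varphi).
\]

\begin{lemma}\label{lem:limX}
The integral $\int_Xj^*\Theta'_m(t,\varphi')\wedge\gamma$ tends to $\pm\int_Z\gamma$, with a sign that depends only on $r$.
\end{lemma}

\begin{proof}
On each component of $X$,
\begin{equation}\label{eq:restriction}
j^*\Theta'_m(t,\varphi')=\sum_{Q(x)+Q(w)=m}\varphi(g^{-1}x)\,\varphi_W(w)\,\kappa(x,t).
\end{equation}
Here $x$ and $w$ run through fixed lattices and $x\neq0$. Let $H\geq1$ be a height function on $X$, constant if $X$ is compact. By reduction theory, there is an $A>0$ such that, uniformly on $X$,
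\[
\|x\|_z\gg H(z)^{-A},\qquad\sum_{x,w}e^{-\pi R(x,z)}\ll H(z)^A .
\]
The second bound uses \eqref{eq:majorant} for $V'$. In this proof, $\gg$ and $\ll$ between real quantities denote inequalities up to a constant.

Let $\mathcal U$ be a relatively compact neighbourhood of the images of the finitely many orbits of $D_x$ that occur in \eqref{eq:restriction}. By Lemma \ref{lem:chain}(a), it can be chosen with closure disjoint from $Y$. There are three kinds of terms in \eqref{eq:restriction}, and $R$ is bounded below for each.
\begin{itemize}
\item If $Q(x)$ is totally positive, it takes finitely many values, and $R_i$ equals $2Q(x)_i$ times the square of the hyperbolic sine of the distance to $D_x$ in $D_i$. So $R\gg1$ outside $\mathcal U$.
\item If $Q(x)$ is non-zero and not totally positive, then $R\geq2\max_i(-Q(x)_i)>0$. The values $Q(x)$ lie in a lattice in $F$ and satisfy $Q(x)_i\leq m_i$. So only finitely many of them have $\max_i(-Q(x)_i)\leq1$, and $R\gg1$ everywhere.
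\item If $Q(x)=0$, then $2R=\|x\|_z^2\gg H(z)^{-2A}$ everywhere.
\end{itemize}
If $R\geq\epsilon>0$ and $t\geq1$, then \eqref{eq:majorant} and \eqref{eq:gauss} give
\[
|\kappa(x,t)|_z\ll(1+\epsilon^{-1})^{(r+2)/2}\,e^{-\pi(t-1)\epsilon}\,e^{-\pi R(x,z)} .
\]
Hence, outside $\mathcal U$, the sum \eqref{eq:restriction} is bounded by a power of $H$ independently of $t$. It also tends to $0$ there, locally uniformly and with all its derivatives. Inside $\mathcal U$ the same holds for the sum of the terms of the second and third kinds.

Split $\gamma$ by a partition of unity into three pieces: one compactly supported near $Y$ and outside $\mathcal U$, one smooth and rapidly decreasing that vanishes on $\mathcal U$, and one smooth with compact support that equals $\gamma$ on $\mathcal U$. The first piece contributes $0$ in the limit, by the convergence of all derivatives. The second contributes $0$ by dominated convergence. The third contributes $\pm\int_Z\gamma$, by the Thom property.
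\end{proof}

Since $\varphi$ is null, $Z=\partial C_Z$ for a compact chain $C_Z$, which may be taken transverse to $Y$. By Lemma \ref{lem:chain}(c) one has $d\gamma=\pm(N\eta-\delta_Y)$. Stokes' formula for currents (cf.~\cite{HLZ}) therefore gives
\[
\int_Z\gamma=\pm N\int_{C_Z}\eta\ \pm\ C_Z\cdot Y\equiv\pm N\sum_{w\in\mathcal W}\varphi_W(w)\,\alpha(m-Q(w),\varphi,\eta)\pmod\Z .
\]
Together with Lemmas \ref{lem:limC} and \ref{lem:limX}, this shows that $a(m)$ is congruent to the $m$-th coefficient on the right of \eqref{eq:key}. The sign depends only on $r$ and is absorbed into $N$. This proves Proposition \ref{prop:key}. \qed

\subsection{Division by the theta series}\label{sec:division}
The formal series below are supported on $0$ and the totally positive elements of a lattice in $F$. In the ring of such series, one with integer coefficients and constant term $1$ has an inverse with integer coefficients. An example is $\theta(\varphi_W)$, when $\varphi_W$ is the characteristic function of a lattice.

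\subsubsection{Proof of Theorem \ref{thm:modQ}}
Fix $U$, an admissible $h$ and $\eta\in\cH^U_\Q$, and abbreviate $A_\lambda(\varphi,\eta)$ to $A(\varphi)$. Extend $\lambda$ to a $\Q$-linear map $\C\to\Q$ that vanishes on $\Q$. Apply Proposition \ref{prop:key} to a multiple of $h^{-1}\eta$ with integral periods, and apply $\lambda$ to \eqref{eq:key}. This gives, for each $U'$, a constant $c\in\Q^\times$ such that
\begin{equation}\label{eq:product}
\cF^\lambda(h\varphi\otimes\varphi_W)=c\cdot\theta(\varphi_W)\cdot A(\varphi)
\end{equation}
for all $\varphi\in S(V,\Z)^U$ and $\varphi_W\in S(W,\Z)$ with $h\varphi\otimes\varphi_W$ invariant under $U'$. Any finite set of such pairs is covered by a single small $U'$.

In particular, $\theta(\varphi_W)A(\varphi)$ is the expansion of a form $f_{\varphi_W}\in M_3$ for every $\varphi_W$. Cross-multiplying shows that the meromorphic function $f_{\varphi_W}/\theta(\varphi_W)$ does not depend on $\varphi_W$. The series $\theta(\varphi_W)$ have no common zero, because the theta series of the lattice $nL$ tends to $1$ pointwise as $n\to\infty$. The quotient is therefore holomorphic, and lies in $M_{3/2}$. Its expansion is $A(\varphi)$, as one sees by taking $\theta(\varphi_W)$ invertible.

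Now fix $g\in\Mp_2(\Af)$, a function $\varphi\in S(V,\Z)^U$, and $\varphi_W$ with $\theta(\varphi_W)\neq0$. Write $g\varphi$ and $g\varphi_W$ as linear combinations of elements of $S(V,\Z)^U$ and $S(W,\Z)$. Choose $U'$ so small that \eqref{eq:product} holds for all the pairs involved. The operator $h$ commutes with $g$, and $\cF^\lambda$ is equivariant by Lemma \ref{lem:rational}. Hence
\[
\theta(g\varphi_W)\,A(g\varphi)=g\bigl(\theta(\varphi_W)A(\varphi)\bigr)=\theta(g\varphi_W)\cdot gA(\varphi),
\]
and so $A(g\varphi)=gA(\varphi)$. Every $A(g\varphi)$ has constant term zero by definition. Thus $A(\varphi)$ vanishes at all cusps. \qed

\subsubsection{Proof of Theorem \ref{thm:modZ}}
Choose $\varphi_W$ to be the characteristic function of a lattice, and put $\theta=\theta(\varphi_W)$ and $f=\cF(\varphi\otimes\varphi_W)$. By \eqref{eq:key},
\begin{equation}\label{eq:quotient}
N\sum_{m\gg0}\alpha(m,\varphi,\eta)\,q^m\equiv\theta^{-1}f\pmod\Z .
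\end{equation}
The first assertion follows from (M1).

By \eqref{eq:key} the coefficients of $f$ lie in the $\Q$-span of $1,\xi_1,\dots,\xi_n$. So
\[
f=f_0+\xi_1f_1+\dots+\xi_nf_n,
\]
where the $f_j\in M_3$ have rational coefficients. By (M1) each $f_j$ has bounded denominators, and hence so does $\theta^{-1}f_j$.

For $j\geq1$ choose $\lambda_j\colon\R/\Q\to\Q$ with $\lambda_j(\xi_j)=1$ and $\lambda_j(\xi_k)=0$ for $k\neq j$. By \eqref{eq:quotient}, the series $\theta^{-1}f_j$ is a rational multiple of $A_{\lambda_j}(\varphi,\eta)$. It is therefore a cusp form of weight $3/2$, by Theorem \ref{thm:modQ}. Multiplying \eqref{eq:quotient} by a common denominator of all the $\theta^{-1}f_j$, including $j=0$, completes the proof. \qed

\section{The Gross--Kohnen--Zagier theorem}\label{sec:gkz}

This last chapter specialises the modularity theorems to the forms attached to $E$.

\subsection{The Shimura--Waldspurger correspondence}
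The following results are due to Waldspurger \cite{Wa1,Wa2}. See also \cite{GS} and \cite{GT} for the local statements.
\begin{enumerate}[(W1)]
\item For each finite place $v$ there is a unique irreducible genuine representation $\sigma_v$ of $\Mp_2(F_v)$ such that
\[
\Hom_{G(F_v)\times\Mp_2(F_v)}\bigl(S(V_v)\otimes\pi^B_v,\ \sigma_v\bigr)\neq0,
\]
and this space is one-dimensional. The representation $\sigma_v$ has a $\psi(m\,\cdot)$-Whittaker functional if and only if $m=Q(x)$ for some $x\in V_v$ and $\pi^B_v$ has a non-zero $T_x(F_v)$-invariant functional.
\item The genuine cuspidal spectrum of $\Mp_2$ over $F$ is multiplicity free.
\item Suppose that $\sigma_f=\bigotimes_v\sigma_v$ occurs among the cusp forms in $M_{3/2}$, and let $m\gg0$. The $m$-th Fourier coefficient is not identically zero on $\sigma_f$ if and only if every $\sigma_v$ has a $\psi(m\,\cdot)$-Whittaker functional and $L(E^{K_m},1)\neq0$.
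\end{enumerate}
A cusp form of weight $3/2$ is said to be \emph{in Shimura correspondence with $E$} if it lies in the $\sigma_f$-isotypic subspace.

\subsection{The main theorem}

\begin{theorem}\label{thm:gkz}
There is a point $P_0\in E(F_{v_0})$ with the following property. For all $U$, $h$, $\varphi$ and $\eta$ as in Definition \ref{def:points}, there are an integer $N\geq1$ and a Hilbert cusp form $\sum c(m)q^m$ of weight $3/2$ with integer coefficients, in Shimura correspondence with $E$, such that
\[
N\cdot P(m,\varphi,\eta)=c(m)\cdot P_0\qquad\text{for all }m\gg0 .
\]
\end{theorem}

\begin{proof}
By Theorem \ref{thm:modQ} and \eqref{eq:invariance}, each $\lambda\colon\R/\Q\to\Q$ gives an element
\[
A_\lambda\in\Hom_{G(\Af)\times\Mp_2(\Af)}\bigl(S(V)\otimes\pi^B_f,\ S_{3/2}\bigr),
\]
where $S_{3/2}\subset M_{3/2}$ is the space of cusp forms. By (W2), the space $S_{3/2}$ is a direct sum of pairwise non-isomorphic irreducible representations. By (W1), the only summand that can receive a non-zero map is $\sigma_f$, and the displayed space has dimension at most one.

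If $\alpha_\Q$ vanishes identically on $\cH_E$, put $P_0=0$. Theorem \ref{thm:modZ} with $n=0$ then gives the assertion.

Otherwise choose $m_0$, $\varphi_0$, $\eta_0$ with $\alpha_\Q(m_0,\varphi_0,\eta_0)\neq0$, and let $\xi\in\R$ represent this value. Choose $\lambda_0$ with $\lambda_0(\xi)=1$. Then $A_{\lambda_0}\neq0$, so every $A_\lambda$ is a multiple of it. Comparing the $m_0$-th coefficients at $(\varphi_0,\eta_0)$ gives $A_\lambda=\lambda(\xi)A_{\lambda_0}$. The maps $\lambda$ separate the points of $\R/\Q$, and so
\begin{equation}\label{eq:line}
\alpha_\Q(m,\varphi,\eta)=\lambda_0\bigl(\alpha_\Q(m,\varphi,\eta)\bigr)\cdot\xi\quad\text{in }\R/\Q
\end{equation}
for all $m$, all rational $\varphi$ and all rational $\eta\in\cH_E$.

Put $P_0=u(\xi)$, and apply Theorem \ref{thm:modZ} to $h\varphi$ and $\eta$ with $n=1$ and $\xi_1=\xi$. The resulting cusp form is a multiple of $A_{\lambda_0}(h\varphi,\eta)$, and therefore lies in $\sigma_f$.
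\end{proof}

G\"artner states his conjecture under the assumptions that $E(F)$ has rank one and that the traces lie in $E(F)$. In that situation, Theorem \ref{thm:gkz} says that their indices with respect to a generator are proportional to the coefficients $c(m)$. He takes one trace $Z(x,g)$ for each $m$. By \eqref{eq:orbits}, this is $Z(m,\varphi)$ when $\varphi$ is the characteristic function of a set that meets $G(\Af)x$ in the single orbit of $g^{-1}x$ under the level group. The next corollary needs neither of his assumptions.

\begin{corollary}\label{cor:consequences}
Fix $E$, $B$ and $v_0$, and let $m$, $\varphi$ and $\eta$ vary.
\begin{enumerate}[(a)]
\item The points $P(m,\varphi,\eta)$ generate a group of rank at most one. If one of infinite order has a non-zero multiple in $E(F)$, then all of them do.
\item If $L(E^{K_m},1)=0$, or if the root number of $E/F$ is $+1$, then $P(m,\varphi,\eta)$ is torsion.
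\item Suppose that $P_0$ has infinite order, and let $m=Q(x)\gg0$. Some $P(m,\varphi,\eta)$ has infinite order if and only if $\pi^B_f$ has a non-zero $T_x(\Af)$-invariant functional and $L(E^{K_m},1)\neq0$.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (a) is immediate, and so is (b) when $P_0$ is torsion. Assume that $P_0$ has infinite order. Then $A_{\lambda_0}$ maps onto $\sigma_f$. By \eqref{eq:line}, some $P(m,\varphi,\eta)$ has infinite order exactly when the $m$-th coefficient is not identically zero on $\sigma_f$. So (W1) and (W3) give (c), and the first case of (b).

For the second case, choose $m$ for which the conditions of (c) hold. By the theorem of Tunnell and Saito \cite{Tu,Sa}, the local root numbers of $E/K_m$ prescribe the invariant of $B$ at every finite place. They also prescribe it correctly at every real place except $v_0$, where $B$ is split although $K_m$ is complex. Hence the root number of $E/K_m$ is $-1$. That of $E^{K_m}$ is $+1$, because its central value is non-zero. So the root number of $E/F$ is $-1$.
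\end{proof}

\subsection{Curves with everywhere good reduction}
Let $F$ be a real quadratic field of narrow class number one, and let $E/F$ have good reduction everywhere. This is the setting of \cite{DL}. The curve is modular by \cite{FLS}, and $\pi$ transfers to no Shimura curve over $F$.

Take $B=\mathrm M_2(F)$ and $r=1$, and let $\delta$ be a unit with $\delta_0>0>\delta_1$. Let $\eta$ come from the newform of $E$, and let $\varphi$ be the characteristic function of the completion of the lattice
\[
\left\{\begin{pmatrix}b&2c\\-2a&-b\end{pmatrix} : a,b,c\in\cO_F\right\},\qquad Q=-\delta(b^2-4ac).
\]
Both are invariant under $\mathrm{PGL}_2(\widehat\cO_F)$. Working at a neat level inside this group only multiplies the points by the index.

Suppose that $\Delta=-m/\delta$ is represented by $b^2-4ac$ and generates the relative discriminant of $K=F(\sqrt\Delta)$. The vectors of length $m$ then correspond to the embeddings of $\cO_K$ into $\mathrm M_2(\cO_F)$, and these are all locally conjugate. So $P(m,\varphi,\eta)$ is a fixed multiple of the trace $P_K$ of the ATR points of the maximal order of $K$. Theorem \ref{thm:gkz} gives, unconditionally,
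\[
N\cdot P_K=c(-\delta\Delta)\cdot P_0
\]
for all these fields $K$, with one integer $N$, one point $P_0$ and one cusp form of weight $3/2$.

\end{document}
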